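\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[subsection]{Definition}
\numberwithin{equation}{section}

\newcommand{\kk}{\Bbbk}
\newcommand{\BA}{\mathbb A}
\newcommand{\CC}{\mathbb C}
\newcommand{\GG}{\mathbb G}
\newcommand{\NN}{\mathbb N}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CA}{\mathcal A}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}
\newcommand{\CK}{\mathcal K}
\newcommand{\CL}{\mathcal L}
\newcommand{\CO}{\mathcal O}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\CS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\CW}{\mathcal W}
\newcommand{\CY}{\mathcal Y}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fR}{\mathfrak R}
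\newcommand{\fp}{\mathfrak p}
\newcommand{\bV}{\mathbf V}
\newcommand{\sm}{\mathsf m}
\newcommand{\sL}{\mathsf L}
\newcommand{\sR}{\mathsf R}
\newcommand{\lam}{\lambda}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Perv}{\mathrm{Perv}}
\newcommand{\Sat}{\mathrm{Sat}}
\newcommand{\Rep}{\mathrm{Rep}}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\ #3&#4\end{smallmatrix}\right)}

\begin{document}
\title[The double affine Grassmannian with modular coefficients]
{The double affine Grassmannian with integral and modular coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the integral and modular geometric Satake equivalence of Mirkovi\'c and Vilonen beyond finite type. For an affine Kac--Moody group of type ADE, we identify a category of perverse sheaves on the double affine Grassmannian with the integrable representations of the dual group. The equivalence holds over $\ZZ[1/\mathsf c]$, where $\mathsf c$ is the determinant of the finite Cartan matrix, and over a field exactly when $\mathsf c$ is invertible in it. For every symmetric Kac--Moody group and every field, we show that IC sheaves realize the simple modules and that their convolutions realize tensor products, with the same morphisms and subobjects. The Grassmannian is understood through its transversal slices, defined as Coulomb branches.
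\end{abstract}
\maketitle

\section{Introduction}

\subsection{The usual affine Grassmannian}
Throughout, $\kk$ is a principal ideal domain, possibly a field. Varieties are complex, and sheaves are sheaves of $\kk$-modules in the classical topology. Let $X$ be an irreducible variety, $j$ the inclusion of its smooth locus, and $E$ a finitely generated $\kk$-module. We put
$$
\Delta(E)={}^pH^0j_!E[\dim X],\qquad \nabla(E)={}^pH^0j_*E[\dim X].
$$
We omit $E$ when $E=\kk$, and $\IC$ is the image of $\Delta\to\nabla$.

Let $G$ be a connected reductive group with affine Grassmannian $\Gr_G=G((s))/G[[s]]$. Write $\Delta^\lam,\IC^\lam,\nabla^\lam$ for the above sheaves on the Schubert variety $\overline{\Gr}{}^\lam_G$.

\begin{Thm}[\cite{MV}]\label{T:MV}
The category $\Perv_{G[[s]]}(\Gr_G,\kk)$ with convolution is equivalent to the tensor category of representations of $G^\vee_\kk$ on finitely generated $\kk$-modules, compatibly with change of scalars. The weight spaces are given by compactly supported cohomology of the semi-infinite orbits. The sheaves $\Delta^\lam$ and $\nabla^\lam$ correspond to the Weyl and dual Weyl modules.
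\end{Thm}

For $\kk=\QQ$ both categories are semisimple. For other $\kk$ the theorem says much more: modular characters, decomposition numbers and extensions are all encoded in the topology of Schubert varieties. Our aim is to prove this for Kac--Moody groups. We use Theorem~\ref{T:MV} only for $G=GL(2)$.

\subsection{Kac--Moody groups}
From now on $G$ has a symmetric generalized Cartan matrix $(a_{ij})_{i,j\in I}$. Let $\Lambda$ be the weight lattice of $G^\vee$, with linearly independent simple roots $\alpha_i$ and with fundamental weights $\omega_i$. We write $\lam_i=\langle\lam,\alpha_i^\vee\rangle$ for a weight $\lam$. We identify $v\in\NN^I$ with $\sum v_i\alpha_i$ and put $|v|=\sum v_i$.

Let $U_\kk$ be the hyperalgebra of $G^\vee$, with its divided powers $e_i^{(k)},f_i^{(k)}$. For dominant $\lam$, let $V_\ZZ(\lam)$ be the lattice generated by a highest weight vector in the integrable simple module $V(\lam)$ over $\QQ$. Let $V^\vee_\ZZ(\lam)$ be the dual lattice for the contravariant form. Base change gives the Weyl module $V_\kk(\lam)$ and the dual Weyl module $V^\vee_\kk(\lam)$. Over a field, the image of the first in the second is the simple module $L_\kk(\lam)$.

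Let $\Pi(\lam)$ be the set of dominant weights of $V(\lam)$. Let $\Rep^\lam_\kk$ be the category of weight modules over $U_\kk$ whose weight spaces are finitely generated and whose weights are weights of $V(\lam)$. Such modules are integrable.

We also need a weaker notion. A \emph{premodule} is a $\Lambda$-graded $\kk$-module $M$ with finitely generated components, together with a representation of $SL(2)_\kk$ on each string $\bigoplus_nM_{\mu+n\alpha_i}$, in which $M_\mu$ has weight $\mu_i$. Thus $e_i^{(k)}$ and $f_i^{(k)}$ act, but no relations between different $i$ are imposed. A weight vector is \emph{singular} if it is killed by all $e_i^{(k)}$ with $k>0$.

\subsection{Transversal slices}
For affine $G$, Braverman and Finkelberg \cite{BF1} proposed to study $\Gr_G$ through its finite-dimensional transversal slices, which they defined as Uhlenbeck spaces. Braverman, Finkelberg and Nakajima \cite{BFN2} later defined slices $\overline\CW{}^\lam_\mu$ for all symmetric $G$ and all $\mu\le\lam$, as Coulomb branches of quiver gauge theories; see also \cite{F}. We use this definition. It gives the usual slices in finite type, and those of \cite{BF1} in affine type A \cite{NT}. We abbreviate $\CW^\lam_v=\overline\CW{}^\lam_{\lam-v}$.

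Each $\CW^\lam_v$ should be thought of as a smooth chart of the stack $G[[s]]\backslash\overline{\Gr}{}^\lam_G$. In Section~\ref{S:glue} we glue these charts, one simple root at a time, and obtain an abelian category $\Perv^\lam_\kk$. Its objects are compatible families $\CF=(\CF_v)$ of perverse sheaves on the $\CW^\lam_v$. It contains objects $\Delta^\nu,\IC^\nu,\nabla^\nu$ for all $\nu\in\Pi(\lam)$.

The \emph{Satake category} $\Sat^\lam_\kk\subset\Perv^\lam_\kk$ is the full subcategory of those $\CF$ for which every simple subquotient of every $\CF_v$ is some $\IC^\nu_v$, with coefficients in a residue field of $\kk$. Such a condition is needed because in infinite type the slices have singular strata which are not indexed by weights.

The torus $T=(\CC^*)^I$ acts on $\CW^\lam_v$ with at most one fixed point $o_v$. Let $\fA_v$ be its attracting set for the diagonal $\CC^*$; it is empty if there is no fixed point. Put
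$$
\Phi(\CF)=\bigoplus_v\Phi_v(\CF),\qquad \Phi_v(\CF)=H^0_c(\fA_v,\CF_v)\ \text{ in weight }\lam-v .
$$
In Section~\ref{S:weight} we make $\Phi$ an exact functor to premodules, on a subcategory containing $\Sat^\lam_\kk$ and all $\Delta^\nu,\nabla^\nu$. Our main result is the following.

\begin{Thm}\label{T:equiv}
Let $G$ be untwisted affine of type ADE, and let $\mathsf c$ be the determinant of the Cartan matrix of the underlying finite root system.
\begin{enumerate}
\item Let $\kk$ be a field, or a principal ideal domain of characteristic zero, in which $\mathsf c$ is invertible. Then $\Phi:\Sat^\lam_\kk\to\Rep^\lam_\kk$ is an equivalence for every dominant $\lam$.
\item If $\kk$ is a field in which $\mathsf c=0$, then the basic Weyl module $V_\kk(\omega_0)$ is not in the image of $\Sat^{\omega_0}_\kk$.
\end{enumerate}
\end{Thm}

For the affine group of type $E_8$ the equivalence therefore holds over $\ZZ$. The next two theorems have no restriction on the symmetric type or on the characteristic.

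\begin{Thm}\label{T:weyl}
\begin{enumerate}
\item We have $\Phi(\Delta^\lam)\cong V_\kk(\lam)$ and $\Phi(\nabla^\lam)\cong V^\vee_\kk(\lam)$.
\item If $\kk$ is a field, then $\Phi(\IC^\lam)\cong L_\kk(\lam)$. Hence $\dim L_\kk(\lam)_{\lam-v}$ is the Euler characteristic of the stalk of $\IC(\CW^\lam_v)$ at $o_v$, and is zero if there is no fixed point.
\item The functor $\Phi$ from $\Sat^\lam_\kk$ to premodules is fully faithful, and it induces bijections on subobjects.
\end{enumerate}
\end{Thm}

\subsection{The convolution}
In \cite{BF2}, Braverman and Finkelberg constructed a convolution morphism onto their slices. They conjectured that the direct image of the IC sheaf is perverse and has the tensor product multiplicities, and they deduced this in affine type A from \cite{Na1}.

For Coulomb branches, a decomposition $\lam=\lam^{(1)}+\dots+\lam^{(r)}$ into dominant weights gives a projective birational morphism $\varpi:\widetilde\CW_v\to\CW^\lam_v$, recalled in Section~\ref{S:conv}. We denote the family $(\varpi_*\IC(\widetilde\CW_v))_v$ by $\IC^{\lam^{(1)}}\star\dots\star\IC^{\lam^{(r)}}$. The decomposition theorem fails in positive characteristic, and the conjecture takes the following form.

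\begin{Thm}\label{T:conv}
Let $\kk$ be any field. Then $\IC^{\lam^{(1)}}\star\dots\star\IC^{\lam^{(r)}}$ is an object of $\Sat^\lam_\kk$, and
$$
\Phi(\IC^{\lam^{(1)}}\star\dots\star\IC^{\lam^{(r)}})\cong L_\kk(\lam^{(1)})\otimes\dots\otimes L_\kk(\lam^{(r)}).
$$
For $\nu\in\Pi(\lam)$ and any $v\ge\lam-\nu$, the composition multiplicity of $\IC^\nu_v$ in $\varpi_*\IC(\widetilde\CW_v)$ equals that of $L_\kk(\nu)$ in this tensor product.
\end{Thm}

\subsection{Earlier work}
All previous Satake theorems in infinite type that we know of have coefficients of characteristic zero. The realization of $V(\lam)$ on attracting sets was conjectured in \cite[Conjecture 3.25]{BFN2} and proved in affine type A by Nakajima \cite{Na2}. Bouthier and Vasserot \cite{BV} work with the Grassmannian as an infinite-dimensional stack. For affine $G$ they obtain an equivalence of semisimple categories with $\overline\QQ_\ell$-coefficients, and they leave convolution and torsion coefficients for the future.

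Several of our tools have earlier sources. Chevalley generators are constructed by restriction to rank one in \cite{Va,Na2}. The moves of \S\ref{SS:moves} are versions of the Hamiltonian reductions of \cite{KPW}, and the twisting by rescalings in \S\ref{SS:G} is in the spirit of \cite{Te}. A relation between hyperbolic stalks and vanishing cycles on Poisson varieties was proposed in \cite{FK}. Section~\ref{S:conv} carries out the local acyclicity argument suggested at the end of \cite{BF2}. The embeddings of slices in Lemma~\ref{L:emb} are due to Muthiah and Weekes \cite{MW} under a conicity hypothesis. The number $\mathsf c$ already governs the modular IC sheaf of the minimal nilpotent orbit closure \cite{Ju}.

Some questions remain open. We do not treat non-symmetric Cartan matrices, and we do not compare $\widetilde\CW_v$ with the Uhlenbeck spaces of \cite{BF2}. We define convolution only for IC sheaves. In indefinite type, Theorem~\ref{T:crit} gives a criterion for $\Phi$ to be an equivalence, but we do not determine the primes that satisfy it.

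\section{Transversal slices}

\subsection{Monopole operators}
Put $m_{ij}=-a_{ij}$ for $i\ne j$, and $m_{ii}=0$. Choose an orientation, that is, integers $c_{ij}\ge0$ with $c_{ij}+c_{ji}=m_{ij}$. Given $v$, let $\bV=\bigsqcup\bV_i$ with $|\bV_i|=v_i$. For $a\in\bV_i$ and $b\in\bV_j$, put $c_{ab}=c_{ij}$ if $i\ne j$ and $c_{ab}=-1$ if $i=j$.

Introduce variables $w_a,y_a$ for $a\in\bV$, and put $A_i(s)=\prod_{a\in\bV_i}(s-w_a)$. The coefficients of the $A_i$ are coordinates on an affine space $\BA^v$. Fix monic polynomials $p_i(s)$, and write $p_a=p_i$ for $a\in\bV_i$. For $S\subset\bV$ put
$$
\sm^+_S=\prod_{a\in S}y_a\prod_{a\in S,\,b\notin S}(w_a-w_b)^{c_{ab}},\qquad
\sm^-_S=\prod_{a\in S}\frac{p_a(w_a)}{y_a}\prod_{a\in S,\,b\notin S}(w_a-w_b)^{c_{ba}}.
$$
The \emph{type} of $S$ is $(|S\cap\bV_i|)_i$. For $0\le u\le v$ define
$$
M^\pm_u(\psi)=\sum_{S\text{ of type }u}\psi(w_S,w_{\bV\setminus S})\,\sm_S^\pm .
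$$
Here the \emph{dressing} $\psi$ is a polynomial, symmetric in each group of variables $S\cap\bV_i$ and $\bV_i\setminus S$.

Let $\CA$ be the algebra generated by all $M_u^\pm(\psi)$. It contains $\CC[\BA^v]$. For $p_i=s^{\lam_i}$ we put $\CW^\lam_v=\Spec\CA$. A change of orientation is compensated by multiplying the $y_a$ by powers of the $A_j(w_a)$. This changes the $M^\pm_u(\psi)$ only by signs, which are trivial for $|u|=1$.

Let $\gamma:\bV\to\ZZ$ be a function. A \emph{standard monomial of shape $\gamma$} is a product with one factor $M^+_u(\psi)$ for each nonempty set $\{\gamma\ge k\}$, $k\ge1$, and one factor $M^-_u(\psi)$ for each nonempty set $\{\gamma\le-k\}$, $k\ge1$. In each factor, $u$ is the type of that set.

\begin{Thm}[\cite{BFN1,We}]\label{T:BFN}
The algebra $\CA$ is the Coulomb branch algebra of the quiver gauge theory with dimension vector $v$ and framing $(\lam_i)$. It is a finitely generated normal domain of dimension $2|v|$. It is closed under the Poisson bracket in which $\{w_a,y_a\}=y_a$ and all other pairs of variables commute. It has a basis over $\CC[\BA^v]$ consisting of standard monomials, at most $\prod v_i!$ of each shape.
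\end{Thm}

See \cite[\S\S5--6]{BFN1}, \cite[Proposition 3.1]{We} and, for the formulas, \cite{MW}. The last assertion is what the proof of generation gives. Namely, $\CA$ is filtered by dominant coweights $\gamma$, and the graded piece at $\gamma$ is free of rank one over the polynomials in $w$ invariant under the stabilizer of $\gamma$. By \cite[Proposition 6.2]{BFN1} it is spanned by the symbols of the standard monomials of shape $\gamma$.

The theorem also holds with mass parameters, that is, for $p_i=\prod_t(s-z_t)^{\lam_i^{(t)}}$ with the variables $z_t$ adjoined to $\CC[\BA^v]$. We denote the restriction of this family to the line $z_t=tz$ by $\CW^z_v\to\BA^1$. It is flat, with fiber $\CW^\lam_v$ at $z=0$. Its other fibers are normal by Lemma~\ref{L:fact} below, so it is normal.

\subsection{Rescaling and factorization}
Let $J$ be the group scheme over $\BA^v$ of tuples $(\varphi_i)$, where $\varphi_i$ is an invertible polynomial modulo $A_i$. It is smooth with connected fibers. It acts on $\Spec\CA$ by the \emph{rescalings} $y_a\mapsto\varphi_i(w_a)y_a$, because these only change the dressings. Constant rescalings give the action of $T$. This action is Hamiltonian, with moment map $h_i=\sum_{a\in\bV_i}w_a$.

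\begin{Lem}\label{L:fact}
Let $v=v^{(1)}+v^{(2)}$ and $p_i=p_i^{(1)}p_i^{(2)}$. Let $U\subset\BA^{v^{(1)}}\times\BA^{v^{(2)}}$ be the open set where $\prod_iA_i^{(1)}p_i^{(1)}$ and $\prod_iA_i^{(2)}p_i^{(2)}$ are coprime. After the \'etale base change $U\to\BA^v$, the algebra $\CA$ becomes equal to the restriction of $\CA^{(1)}\otimes\CA^{(2)}$ to $U$.
\end{Lem}

\begin{proof}
Over $U$, the ring of dressings of type $u$ splits into a product indexed by the decompositions $u=u^{(1)}+u^{(2)}$. In each factor, $\sm^\pm_{S^{(1)}\sqcup S^{(2)}}$ differs from the product of the corresponding expressions for $S^{(1)}$ and $S^{(2)}$ by an invertible dressing. So the generators of either algebra lie in the other.
\end{proof}

\subsection{Matrices}
Define polynomials with coefficients in $\CA$ by
$$
B_i=\sum_{a\in\bV_i}\sm^+_{\{a\}}\frac{A_i(s)}{s-w_a},\qquad
C_i=-\sum_{a\in\bV_i}\sm^-_{\{a\}}\frac{A_i(s)}{s-w_a},\qquad
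P_i=p_i\prod_jA_j^{m_{ij}}.
$$
The coefficients of $B_i$ span the $M^+_{\alpha_i}(\psi)$ over $\CC[\BA^v]$, and those of $C_i$ span the $M^-_{\alpha_i}(\psi)$. For $a\in\bV_i$ we have $B_i(w_a)=y_a\prod_jA_j(w_a)^{c_{ij}}$ and $B_i(w_a)C_i(w_a)=-P_i(w_a)$. So there is a unique polynomial $D_i$ such that
$$
g_i=\begin{pmatrix}A_i&B_i\\ C_i&D_i\end{pmatrix}\quad\text{has determinant }P_i .
$$

Let $\rho=(1,\dots,1)$, viewed as a cocharacter of $T$. Let $\rho_i$ be obtained from $\rho$ by replacing the $i$-th entry by $0$. The attracting set of $\chi\in\NN^I$ is cut out by the $M_u^-(\psi)$ with $\chi\cdot u>0$, and the repelling set by the corresponding $M^+_u(\psi)$. For $\chi=\rho$ we denote these sets by $\fA_v$ and $\fR_v$.

\begin{Lem}\label{L:dim}
\begin{enumerate}
\item On the attracting and repelling sets of $\chi$, every root of $A_j$ with $\chi_j>0$ is a root of $\prod_kp_k$.
\item The variety $\CW^\lam_v$ has at most one $\rho$-fixed point $o_v$. The sets $\fA_v$ and $\fR_v$ have dimension at most $|v|$.
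\item If $v\ne0$, then $\fA_v\cap\{B_i=0\text{ for all }i\}$ and $\fR_v\cap\{C_i=0\text{ for all }i\}$ have dimension less than $|v|$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $\zeta$ be a root of $A_j$ at a given point, and not a root of $\prod p_k$. Put $S=\{a:w_a=\zeta\}$, of type $u$. Apply Lemma~\ref{L:fact} to split off $S$. Then $\sm^\pm_S$ is a combination of the $M_u^\pm(\psi)$, and $\sm^+_S\sm^-_S$ is invertible at the point. This proves (1).

In particular $\fA_v$ and $\fR_v$ lie in one fiber of the flat morphism $\CW^\lam_v\to\BA^v$. This gives (2).

The coordinate ring of the first set in (3) is graded by $\rho$. It is spanned by the basis monomials of shapes $\gamma\ge0$ such that no set $\{\gamma\ge k\}$, $k\ge1$, has exactly one element. A nonzero such $\gamma$ attains its maximum at least twice. So there are $O(k^{|v|-1})$ such monomials of degree at most $k$, which gives the bound. The second set is treated in the same way.
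\end{proof}

\section{Gluing the slices}\label{S:glue}

The constructions of this section apply equally to the family $\CW^z_v$, and they commute with setting $z=0$.

\subsection{Strings}
A \emph{string} $\ell$ consists of a vertex $i$ and the vectors $v=v'+n\alpha_i$, $n\ge0$, where $v'$ is fixed and $v'_i=0$. Fix a string, and choose the orientation so that $c_{ij}=0$ for all $j$. Drop the index $i$ from $g_i,A_i,\dots,P_i$. Put $N=\deg P$, so that $(\lam-v)_i=N-2n$. We introduce three schemes over $\BA^{v'}$; products below are taken over this base.
\begin{itemize}
\item $\CY_n$ parametrizes polynomial matrices $g=\mat ABCD$ of determinant $P$, with $A$ monic of degree $n$ and $\deg B,\deg C<n$.
\item $\CQ$ parametrizes lattices $L\subset\CO[s]^2$ such that $\cT=\CO[s]^2/L$ is locally free over $\CO$ and $s$ has characteristic polynomial $P$ on it.
\item $\CK=GL_2(\CO[s]/P)$ is a smooth group scheme with connected fibers. It acts on $\CQ$.
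\end{itemize}
Taking the span of the columns gives a map $\CY_n\to\CQ$. Let $\CQ^\cyc\subset\CQ$ be the open set where $\cT$ is cyclic, and let $\CY_n^\cyc$ be its preimage. The scheme $\CQ^\cyc=\mathbb P^1(\CO[s]/P)$ is smooth over $\BA^{v'}$. We write $\epsilon_1,\epsilon_2$ for the standard basis of $\CO[s]^2$.

\begin{Lem}\label{L:Y}
\begin{enumerate}
\item The scheme $\CY_n$ is Cohen--Macaulay and flat over $\BA^v$. Its coordinate ring is the subalgebra of $\CA$ generated by the $M^\pm_u(\psi)$ with $u\in\NN\alpha_i$. The complement of $\CY_n^\cyc$ has codimension at least two.
\item The map $\CK\times\CY_n\to\CQ$ is smooth. The images of these maps with $2n\le N$ cover $\CQ$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) Inside $\BA^v\times\BA^{2n}$, the scheme $\CY_n$ is given by the $n$ equations $BC\equiv-P \pmod A$. Their leading terms in $B,C$ define the set $\{BC=0\}$ in $(\CC[s]/A)^2$. This set has dimension $n$, as one sees by fixing the ideal generated by $B$. So $\CY_n$ is a relative complete intersection over $\BA^v$.

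The generic fiber is the torus with coordinates $B(w_a)=y_a$, so by flatness $\CC[\CY_n]$ embeds in $\CA$. Express $M^\pm_u(\psi)$, $u\in\NN\alpha_i$, through $B$ or $C$. It is then a symmetric rational function with at most simple poles on the diagonals, so it is regular on $\CY_n$.

A matrix outside $\CY_n^\cyc$ has the form $(s-\zeta)g'$ with $\zeta$ a root of $P$. Such matrices have codimension at least two in every fiber over $\BA^{v'}$.

(2) We check the lifting criterion for a surjection of Artin local rings. Since $\CK$ is smooth, it suffices to consider a lift $\tilde L$ of the lattice of some $g\in\CY_n$. Lift the columns of $g$ to a basis of $\tilde L$. The determinant of this basis is a unit times the characteristic polynomial. By Weierstrass preparation, its upper left entry is a unit times a monic polynomial of degree $n$. Both units lift $1$, and we remove them by rescaling the columns. Now reduce $B$ modulo $A$ by a column operation, and reduce $C$ modulo $A$ by a row operation. The latter is an element of $\CK$ lifting $1$. This proves smoothness.

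The covering statement follows from the Smith normal form.
\end{proof}

\subsection{The varieties $\CG_\ell$}\label{SS:G}
Let $\CG^\cyc$ be the scheme of triples $(L,(\tau_j),x)$ modulo an equivalence relation. Here $L\in\CQ^\cyc$, $x\in\CW^\lam_{v'}$, and $\tau_j$ is a generator of $\cT/A_j\cT$ for each $j$ with $m_{ij}>0$. The relation is
$$
(L,(\varphi_j\tau_j),x)\sim(L,(\tau_j),(\varphi_j^{m_{ij}})\cdot x),\qquad(\varphi_j)\in J .
$$
In other words, for $b\in\bV_j$ the coordinate $y_b$ is replaced by the element $y_b\tau_j^{\otimes m_{ij}}$ of $(\cT/(s-w_b))^{\otimes m_{ij}}$. Locally over $\CQ^\cyc$, the scheme $\CG^\cyc$ is isomorphic to $\CQ^\cyc\times\CW^\lam_{v'}$.

Define $\CG_\ell=\CG^\lam_\ell$ as the relative spectrum over $\CQ$ of the direct image of the structure sheaf of $\CG^\cyc$. It carries commuting actions of $\CK$ and of the rescalings at the vertices $j\neq i$.

\begin{Prop}\label{P:chart}
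There is an isomorphism $\CW^\lam_v\cong\CY_n\times_\CQ\CG_\ell$. At a general point it is given by $g_i$, by $\tau_j=\epsilon_2$, and by the coordinates $(w_b,y_b)_{b\notin\bV_i}$. The complement of the preimage of $\CY_n^\cyc$ in $\CW^\lam_v$ has codimension at least two.
\end{Prop}

\begin{proof}
Put $Z=\CY_n^\cyc\times_\CQ\CG^\cyc$. By Lemma~\ref{L:Y}(2), $\CK$-equivariance and flat base change, the fiber product in the statement is $\Spec\CO(Z)$. So we must prove that $\CO(Z)=\CA$. The last assertion then follows, because $Z$ is an open subset of the normal affine variety $\CW^\lam_v$ with the same functions.

Both $Z$ and $\CW^\lam_v$ are normal and flat over $\BA^v$. Let $R$ be the product of the resultants of $A$ with the $A_j$ such that $m_{ij}>0$. Where $R\ne0$, the vector $\epsilon_2$ generates each $\cT/A_j\cT$. By Lemma~\ref{L:Y}(1),
$$
\CO(Z)[R^{-1}]=\CC[\CY_n\times\CW^\lam_{v'}][R^{-1}].
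$$
This ring equals $\CA[R^{-1}]$, because the factors of $\sm^\pm_S$ that involve both $\bV_i$ and its complement are now invertible dressings.

By normality and flatness, it remains to compare the two rings over the generic point of each divisor $w_a=w_b$, where $a\in\bV_i$ and $b\in\bV_j$. Put $w=w_a-w_b$ and $m=m_{ij}$. We work \'etale locally and omit the other, invertible, variables $y$. Then $\CY_n$ has coordinates $y_a$ and $w^m/y_a$. By Lemma~\ref{L:fact}, $\CA$ is generated by
$$
y_a,\quad w^m/y_a,\quad w^my_b,\quad y_b^{-1},\quad (y_ay_b)^{\pm1}.
$$
So $\CW^\lam_v$ is the product of $\CY_n$ with a copy of $\GG_m$ with coordinate $y_ay_b$.

The divisor $w=0$ in $\CY_n$ has two components. At the generic point of the first, $y_a$ is a unit and $\epsilon_2$ generates $\cT$ at $w_b$. So the $\GG_m$-coordinate on $Z$ is $y_b$. At the generic point of the second, $w^m/y_a$ is a unit, $\epsilon_1$ generates, and $\epsilon_2=-(A/C)\epsilon_1$. So the coordinate is $w^my_b$ up to a unit. In both cases it is $y_ay_b$ up to a unit, as required.
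\end{proof}

Write $\sigma:\CW^\lam_v\to\CG_\ell$ for the projection. The maps $\CK\times\CW^\lam_v\to\CG_\ell$ are smooth, and those with $2n\le N$ cover. Hence $\CG_\ell$ is a normal variety of dimension $2|v'|+N$. The functor $\sigma^*[2n-N]$ is exact on $\CK$-equivariant perverse sheaves, and it preserves $\Delta(E)$, $\nabla(E)$ and $\IC$.

In the situation of Lemma~\ref{L:fact} we have $\cT=\cT^{(1)}\oplus\cT^{(2)}$. So $\CQ$ factorizes, as in the Beilinson--Drinfeld Grassmannian. Therefore $\CG^\cyc$ and $\CG_\ell$ factorize too.

\begin{Lem}\label{L:compat}
If $x\in\CW_v$ factorizes as $(x^{(1)},x^{(2)})$, then $\sigma(x)$ factorizes as $(\kappa^{(1)}\sigma(x^{(1)}),\kappa^{(2)}\sigma(x^{(2)}))$. Here each $\kappa^{(t)}$ is the product of an element of $\CK$ and a rescaling. If $C(x)=0$, that element is diagonal and $\kappa^{(t)}$ depends only on the image of $x$ in $U$.
\end{Lem}

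\begin{proof}
We have $B^{(1)}\equiv B$ and $C^{(1)}\equiv C/P^{(2)}$ modulo $A^{(1)}$. So after inverting $A^{(2)}P^{(2)}$, the matrix $g^{(1)}$ is obtained from $g$ by column operations and left multiplication by
$$
\begin{pmatrix}1&0\\ {*}&A^{(2)}/P^{(2)}\end{pmatrix},
$$
where $*=0$ if $C=0$. This matrix multiplies $\epsilon_2$ by $A^{(2)}/P^{(2)}$, which is compensated by a rescaling. The identity thus holds at general points, and hence everywhere. The second factor is symmetric.
\end{proof}

\subsection{Left and right moves}\label{SS:moves}
Let $n\ge1$. Consider the open subset of $\CY_n$ where $C$ has degree exactly $n-1$, with leading coefficient $q_1$. Let $s+q_0$ be the quotient of $q_1A$ by $C$, and put $\theta=\mat0{q_1^{-1}}{-q_1}{s+q_0}$. Adding a unique multiple of the first column of $\theta g$ to the second gives a matrix $g^-\in\CY_{n-1}$. The map $g\mapsto(g^-,q_1,q_0)$ identifies our open subset with the product of $\CY_{n-1}$, $\GG_m$ and $\BA^1$.

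By Proposition~\ref{P:chart}, the rule $\sigma(\sL_ix)=\theta\sigma(x)$ defines the \emph{left move}
$$
\sL_i:\{\deg C_i=v_i-1\}\longrightarrow\CW^\lam_{v-\alpha_i}.
$$
It is a trivial fibration with fiber $\GG_m\times\BA^1$. The transposed construction gives $g^-=\eta g\theta'$, with $\eta$ lower unipotent. The rule $\sigma(\sR_ix)=\eta\sigma(x)$ defines the \emph{right move} $\sR_i$ on $\{\deg B_i=v_i-1\}$.

Since $\eta$ fixes $\epsilon_2$, the move $\sR_i$ preserves $(A_k,C_k)$ for $k\ne i$. It therefore multiplies $B_k$ by $(A^-/A)^{m_{ik}}$ modulo $A_k$. Pairing with the first column of $g^-$ by the determinant shows that $\theta\epsilon_2=(A/A^-)\epsilon_2$ in the cokernel of $g^-$, at the general root of $A_k$ if $m_{ik}>0$. So $\sL_i$ preserves $(A_k,B_k)$ for $k\ne i$.

Note also that the first column of $g^-$ under $\sL_i$ depends only on the first column of $g$, and similarly for rows under $\sR_i$. Hence for $i\ne j$ the two composites of $\sL_i$ and $\sR_j$ have the same domain. They give the same $(A_i,C_i)$, and the same $(A_k,B_k)$ for $k\ne i$. These are birational coordinates, so
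\begin{equation}\label{E:square}
\sL_i\sR_j=\sR_j\sL_i\qquad(i\ne j).
\end{equation}

\begin{Def}
An object of $\Perv^\lam_\kk$ consists of
\begin{itemize}
\item a $T$-equivariant perverse sheaf $\CF_v$ on each $\CW^\lam_v$;
\item a $\CK$-equivariant perverse sheaf $\CF_\ell$ on each $\CG_\ell$;
\item an isomorphism $\CF_v\cong\sigma^*\CF_\ell[2n-N]$ for each $v\in\ell$.
\end{itemize}
These data identify $\CF_v$, on the domain of a move, with the shifted pull-back of $\CF_{v-\alpha_i}$. We require that the two sides of \eqref{E:square} induce the same identification.
\end{Def}

This is an abelian category. The sheaves $\Delta(E)$, $\IC$ and $\nabla(E)$ on the various spaces form objects $\Delta^\lam(E)$, $\IC^\lam$ and $\nabla^\lam(E)$. For them the last requirement can be checked on the smooth locus, where it is obvious.

\section{The weight functors}\label{S:weight}

\subsection{Hyperbolic restriction}\label{SS:hyp}
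Let $\CC^*$ act on an affine variety $X$, with fixed locus $X^0$, attracting set $X^+$ and repelling set $X^-$. For an equivariant complex $\CF$, let $\CT(\CF)$ be the direct image with compact supports of $\CF|_{X^+}$ to $X^0$.

By Braden's theorem \cite{Br}, restriction of cohomology classes identifies the direct image of $R\Gamma_{X^-}\CF$ with $\CT(\CF)$. The first description commutes with inverse images under base change, and the second with direct images. As a formal consequence, $\CT$ commutes with the vanishing cycles $\phi_h$ of an invariant function $h$; see \cite[\S3]{Ri}. We normalize $\phi_h$ to be t-exact \cite[Corollary 10.3.13]{KS}. Then $\phi_h$ is the identity for $h=0$.

Put $h_\chi=\sum\chi_ih_i$. We call a $T$-equivariant complex $\CF$ on $\CW^\lam_v$ \emph{tame} if $\phi_{h_\chi}\CF$ is supported on the $\chi$-fixed locus, for $\chi=\rho$ and for all $\chi=\rho_i$. The perverse cohomology sheaves of a tame complex are tame. Among equivariant perverse sheaves, tameness passes to subquotients and extensions. An object of $\Perv^\lam_\kk$ is tame if all its $\CF_v$ are.

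\begin{Lem}\label{L:tame}
\begin{enumerate}
\item If $\CF$ is tame, then $\CT_\chi\CF\cong\phi_{h_\chi}\CF$. So $\CT_\chi$ is t-exact on tame complexes.
\item The complexes $j_!E$ and $j_*E$ are tame. Hence so are $\Delta(E)$, $\nabla(E)$ and $\IC$.
\end{enumerate}
\end{Lem}

\begin{proof}
The function $h=h_\chi$ vanishes on the fixed locus, by Lemma~\ref{L:dim}. Thus $\CT\CF=\phi_h\CT\CF=\CT\phi_h\CF=\phi_h\CF$.

At a point which is not fixed, the vector field $\{h,\cdot\}$ is nonzero. So $\{F,h\}\ne0$ there for some function $F$. The flow of $\{F,\cdot\}/\{F,h\}$ identifies a neighbourhood of the point with a product $X'\times\text{disc}$, in such a way that $h$ is the projection to the disc. The complexes $j_!E$ and $j_*E$ are pulled back from $X'$, so they have no vanishing cycles there.
\end{proof}

\subsection{The action of $SL(2)$}\label{SS:sl2}
Let $\CF\in\Perv^\lam_\kk$ be tame, and fix a string $\ell$. By Lemmas~\ref{L:dim} and~\ref{L:Y}, the $\rho_i$-fixed locus of $\CW^\lam_v$ is a closed subvariety of $\CY_n$ on which $A_j=s^{v_j}$ for $j\ne i$. Therefore the $\rho_i$-fixed locus of $\CG_\ell$ is a closed subvariety of the corresponding fiber of $\CQ$. That fiber is the Schubert variety $\overline{\Gr}{}^{(N,0)}_{GL(2)}$.

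Put $\CS_\ell=\CT_{\rho_i}\CF_\ell$. By base change, its pull-back to $\CY_n$, shifted by $2n-N$, is $\CT_{\rho_i}\CF_v$. This is perverse for all $n$. Hence $\CS_\ell$ is an object of the Satake category of $GL(2)$.

The set $\fA_v$ is the part of the $\rho_i$-attracting set where $C=0$. So it is the part lying over
$$
S_n=\left\{\mat{s^n}B0{s^{N-n}}:\ \deg B<n\right\}.
$$
The corresponding lattices form the intersection of a semi-infinite orbit with $\overline{\Gr}{}^{(N,0)}$. By base change,
$$
\Phi_v(\CF)=H_c^{2n-N}(S_n,\CS_\ell).
$$
Theorem~\ref{T:MV} now gives an action of $SL(2)_\kk$ on $\bigoplus_{v\in\ell}\Phi_v(\CF)$. We fix the Chevalley generators once and for all, so that $f$ raises $n$. Thus $\Phi$ is an exact functor from tame objects to premodules, compatible with change of scalars.

\begin{Prop}\label{P:cyclic}
\begin{enumerate}
\item The premodules $\Phi(\Delta^\lam_\ZZ)$ and $\Phi(\nabla^\lam_\ZZ)$ are free over $\ZZ$. Their tensor products with $E$ are $\Phi(\Delta^\lam(E))$ and $\Phi(\nabla^\lam(E))$.
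\item The premodule $\Phi(\Delta^\lam(E))$ is generated under the $f_i^{(k)}$ by its weight space of weight $\lam$, which is $E$.
\item Every nonzero singular vector of $\Phi(\nabla^\lam(E))$ has weight $\lam$.
\end{enumerate}
\end{Prop}

\begin{proof}
Let $\fA_v^\circ$ and $\fR_v^\circ$ be the intersections of $\fA_v$ and $\fR_v$ with the smooth locus of $\CW^\lam_v$. By Lemma~\ref{L:tame} and Braden's theorem,
$$
\Phi_v(\Delta^\lam(E))=H_c^{2|v|}(\fA_v^\circ,E),\qquad\Phi_v(\nabla^\lam(E))=H^{BM}_{2|v|}(\fR_v^\circ,E).
$$
By Lemma~\ref{L:dim}(2), these are sums of copies of $E$ indexed by the components of dimension $|v|$. This proves (1).

For (2) we may assume, by (1), that $E=\kk$ is a field. Let $v\ne0$, and let $\xi$ be a nonzero functional on $\Phi_v(\Delta^\lam)$ killing the images of all $f_i^{(k)}$, $k>0$. Fix $i$. By Frobenius reciprocity for $SL(2)$, we have $2n\le N$, and $\xi$ is induced by a morphism $\CS_\ell\to\nabla^{(N-n,n)}$. The support of the target consists of the lattices divisible by $s^n$. It meets $S_n$ only at $B=0$. So $\xi$ kills the image of $H_c^{2n-N}(S_n\cap\{B\ne0\},\CS_\ell)$.

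This image contains the class of every component of $\fA_v^\circ$ on which $B_i\not\equiv0$. By Lemma~\ref{L:dim}(3), every component of dimension $|v|$ has this property for some $i$. Hence $\xi=0$, a contradiction.

For (3), let $\xi\in\Phi_v(\nabla^\lam(E))$ be singular and nonzero, and fix $i$. Then $2n\le N$, and $\xi$ comes from a morphism $\Delta^{(N-n,n)}\to\CS_\ell$. The pull-back of the source to $\CY_n$ is supported at the single matrix $\mathrm{diag}(s^n,s^{N-n})$. So $\xi$ comes from the costalk of $\CT_{\rho_i}\nabla(E)$ at this matrix.

By Braden's theorem, that costalk is the cohomology of $\nabla(E)$ with supports in $\fR_v\cap\{C_i=0\}$. Braden's isomorphisms for $\rho_i$ and for $\rho$ are compatible, both being restriction of classes. So the cycle $\xi$ on $\fR_v^\circ$ is supported on $\{C_i=0\}$. This holds for every $i$, and Lemma~\ref{L:dim}(3) gives $v=0$.
\end{proof}

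\section{Convolution}\label{S:conv}

In this section $\kk$ is a field and $\lam=\sum_{t=1}^r\lam^{(t)}$.

\subsection{The convolution morphism}
We recall the partial resolution defined by flavor symmetry \cite{BFN1}. Enlarge the quiver by vertices $\infty_1,\dots,\infty_r$ of dimension one, with $c_{\infty_t,i}=\lam_i^{(t)}$ and $c_{i,\infty_t}=0$, and remove the framing. Let $\hat\CA$ be the resulting algebra, and let $z_t=w_{\infty_t}$.

The algebra $\hat\CA$ is graded by $\ZZ^r$, by the degrees in the $y_{\infty_t}$. By Theorem~\ref{T:BFN}, $\hat\CA_0$ is the algebra $\CA$ with mass parameters $z_t$. Put $\vartheta=(r,r-1,\dots,1)$ and consider the projective morphism
$$
\varpi:\Proj\bigoplus_{k\ge0}\hat\CA_{k\vartheta}\longrightarrow\Spec\hat\CA_0 .
$$
Its fiber at $z_1=\dots=z_r=0$ is the convolution morphism $\widetilde\CW_v\to\CW^\lam_v$.

\begin{Lem}\label{L:equising}
The source of $\varpi$ is analytically locally a product over $\BA^r$. The morphism $\varpi$ is an isomorphism where the $z_t$ are distinct, and it is birational at $z=0$.
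\end{Lem}

\begin{proof}
The source is covered by the spectra of the rings $\hat\CA[F^{-1}]_0$, where $F$ is a standard monomial of degree $k\vartheta$ with $k>0$. For each $t$, such a monomial has a factor $F_t$ of degree $(1,\dots,1,0,\dots,0)$, with $t$ ones. The derivation $F_t^{-1}\{\cdot,F_t\}$ preserves $\hat\CA[F^{-1}]_0$. It sends $z_{t'}$ to $1$ for $t'\le t$ and to $0$ for $t'>t$. The flows of these $r$ vector fields give the product structure.

Suppose that the $z_t$ are distinct. For each $t$, use Lemma~\ref{L:fact} to split off the set $S$ of all variables equal to $z_t$. Then $\sm_S^+$ is a unit whose degree is the $t$-th basis vector. So $\hat\CA$ is \'etale locally a Laurent polynomial ring over $\hat\CA_0$, and $\varpi$ is an isomorphism.

The same holds, with the units $y_{\infty_t}$, wherever no $w_a$ with $a\in\bV$ equals any $z_t$. At $z=0$ this locus is dense in $\widetilde\CW_v$, by flatness over $\BA^v$.
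\end{proof}

\begin{Prop}\label{P:fusion}
The complexes $\varpi_*\IC(\widetilde\CW_v)$ are perverse, and they form a tame object $\mathcal C$ of $\Perv^\lam_\kk$. The canonical map $\Delta^\lam\to\nabla^\lam$ factors through $\mathcal C$. There is an isomorphism of premodules $\Phi(\mathcal C)\cong\bigotimes_t\Phi(\IC^{\lam^{(t)}})$.
\end{Prop}

\begin{proof}
Restrict to the line $z_t=tz$. We use the following standard fact. A complex with $\phi_z=0$ which is perverse for $z\ne0$ is the intermediate extension of its restriction to $z\neq 0$. Moreover, its restriction to $z=0$, shifted by $-1$, is perverse.

By Lemma~\ref{L:equising} and properness, the direct image of $\IC$ under $\varpi$ has $\phi_z=0$. It therefore equals $\IC(\CW^z_v)$. Put $\CF_v=\IC(\CW^z_v)[-1]$ and $\CF_\ell=\IC(\CG^z_\ell)[-1]$. These complexes have $\phi_z=0$. Their restrictions to $z=0$ form an object $\mathcal C$ of $\Perv^\lam_\kk$, with $\mathcal C_v=\varpi_*\IC(\widetilde\CW_v)$.

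The smooth locus of the special fiber lies in the smooth locus of the family. So $\mathcal C$ is the constant sheaf there, which gives $\Delta^\lam\to\mathcal C\to\nabla^\lam$. The variety $\widetilde\CW_v$ is Poisson, with moment map $(h_i)$. So the proof of Lemma~\ref{L:tame}(2) applies to it, and $\mathcal C$ is tame by properness.

Let $\fA^z_v$ be the attracting set in the family. The direct image with compact supports of $\CF_v|_{\fA^z_v}$ to $\BA^1$ has $\phi_z=0$, by \S\ref{SS:hyp}. Over $z\ne0$, Lemmas~\ref{L:fact} and~\ref{L:dim} identify $\fA^z_v$ with the constant family whose fiber is
\begin{equation}\label{E:attr}
\bigsqcup_{v=\sum v^{(t)}}\ \prod_t\fA^{\lam^{(t)}}_{v^{(t)}},
\end{equation}
and they identify $\CF_v$ with the external product of the IC sheaves. So the direct image is a constant sheaf on $\BA^1$. Parallel transport from $z=0$ to $z=1$ gives a graded isomorphism $\Phi(\mathcal C)\cong\bigotimes_t\Phi(\IC^{\lam^{(t)}})$.

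It remains to show that this isomorphism respects the $i$-th $SL(2)$. The complex $\CT_{\rho_i}\CF_\ell$ has $\phi_z=0$. For $z\ne0$ it is a direct sum indexed by the decompositions $v'=\sum v'^{(t)}$. Each summand lies over the line $A_j=\prod_t(s-z_t)^{v'^{(t)}_j}$. There $\CQ$ is a closed part of the Beilinson--Drinfeld Grassmannian of $GL(2)$, and the summand is the external product of the sheaves $\CS_{\ell^{(t)}}$ attached to the $\IC^{\lam^{(t)}}$.

So $\CT_{\rho_i}\CF_\ell$ is the direct sum of the fusion sheaves of \cite[\S5]{MV}. The tensor structure on the weight functors \cite[Proposition 6.4]{MV} is parallel transport in the cohomology of the families of semi-infinite orbits. By base change, as in \S\ref{SS:sl2}, this is the parallel transport used above.

The identification of the fiber at $z=1$ with \eqref{E:attr} is now made through the factorization of $\CG_\ell$. By Lemma~\ref{L:compat}, on each piece it differs from the previous one by an element of a connected group which acts on that piece and for which the sheaf is equivariant. So both induce the same map on cohomology. Finally, the Koszul signs caused by the shifts depend only on the parities of the numbers $N^{(t)}$. They are constant on each summand, and so do not affect equivariance.
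\end{proof}

\section{The Kac--Moody relations}

\subsection{Rational coefficients}
Let $\kk=\QQ$. As a mixed Hodge module, the kernel of $\Delta^\lam_v\to\IC^\lam_v$ has weights less than $2|v|$. Hence so does its image under $\Phi_v$. That image is a subspace of $H_c^{2|v|}(\fA_v^\circ)$, which is pure of weight $2|v|$, so it is zero. Together with the dual argument for $\fR_v$, this gives
$$
\Phi(\Delta^\lam)=\Phi(\IC^\lam)=\Phi(\nabla^\lam).
$$
Denote this premodule by $V^\lam$, and its top vector by $\xi_\lam$. Propositions~\ref{P:cyclic} and~\ref{P:fusion} show the following.
\begin{itemize}
\item[(a)] $V^\lam$ is generated by $\xi_\lam$ under the $f_i$.
\item[(b)] The common kernel of the $e_i$ on $V^\lam$ is $\QQ\xi_\lam$.
\item[(c)] $V^\lam$ embeds in $\bigotimes_tV^{\lam^{(t)}}$, with $\xi_\lam$ going to the product of the top vectors.
\end{itemize}
These three properties force the missing relations.

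\begin{Prop}\label{P:rel}
For $i\ne j$ we have $[e_i,f_j]=0$ on $V^\lam$.
\end{Prop}

\begin{proof}
The free Lie algebra on the $e_k,f_k$ is graded by the root lattice, and it acts on every $V^\lam$. Write $\xi_k=\xi_{\omega_k}$. Let $\fp$ be the stabilizer of all the lines $\QQ\xi_l$, and let $\fp_k$ be the stabilizer of those with $l\ne k$. These are graded subalgebras, with $e_l\in\fp\subset\fp_k$ and $f_k\in\fp_k$. By (c), $\fp$ stabilizes every line $\QQ\xi_\lam$.

We claim that a homogeneous $x\in\fp_k$ of degree $-\beta\ne-\alpha_k$ lies in $\fp$. We may assume that $\beta\ne0$ and that $\omega_k-\beta$ is a weight of $V^{\omega_k}$. We must show that $x\xi_k=0$, and we use induction on $|\beta|$. By (a), $|\beta|\ge2$.

Suppose that $|\beta|=2$. By (a) and the representation theory of $\mathfrak{sl}_2$, we have $\beta=\alpha_k+\alpha_l$ with $m_{kl}>0$, and then $f_kf_l\xi_l\ne0$. By (a) and (c), the vector $x(\xi_l\otimes\xi_k)=\xi_l\otimes x\xi_k$ is a linear combination of
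\begin{align*}
f_kf_l(\xi_l\otimes\xi_k)&=f_kf_l\xi_l\otimes\xi_k+f_l\xi_l\otimes f_k\xi_k,\\
f_lf_k(\xi_l\otimes\xi_k)&=f_l\xi_l\otimes f_k\xi_k+\xi_l\otimes f_lf_k\xi_k .
\end{align*}
Comparing weights in the first factor shows that both coefficients vanish.

Suppose that $|\beta|\ge3$. For each $l$, the element $[e_l,x]$ lies in $\fp_k$, and its degree is neither $0$ nor $-\alpha_k$. By induction it kills $\xi_k$. So all $e_l$ kill $x\xi_k$, and $x\xi_k=0$ by (b). The claim is proved.

It follows that $[x,f_k]\in\fp$ whenever $x\in\fp$ is homogeneous of nonzero degree. Now take $x=[e_i,f_j]$, which lies in $\fp$ for weight reasons. In the degree of an iterated bracket $[\dots[x,f_{k_1}],\dots,f_{k_q}]$, the coefficient of $\alpha_j$ is negative. So all these brackets lie in $\fp$ and kill $\xi_\lam$. Therefore $x$ kills every vector $f_{k_1}\cdots f_{k_q}\xi_\lam$, and these span $V^\lam$.
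\end{proof}

\subsection{Proof of Theorem~\ref{T:weyl}(1) and (2)}
The Serre relations follow from Proposition~\ref{P:rel} and integrability. Hence $V^\lam=V(\lam)$.

By Proposition~\ref{P:cyclic}, $\Phi(\Delta^\lam_\ZZ)$ is the lattice generated by $\xi_\lam$, which is $V_\ZZ(\lam)$. The lattice $\Phi(\nabla^\lam_\ZZ)$ has top weight space $\ZZ\xi_\lam$, and it has no lower singular vectors modulo any prime. So its dual lattice is generated by $\xi_\lam$, and it equals $V_\ZZ^\vee(\lam)$. Base change gives (1).

By exactness, $\Phi(\IC^\lam)$ is the image of $V_\kk(\lam)\to V^\vee_\kk(\lam)$. Finally, $\CC^*$ acts on $\fA_v\setminus\{o_v\}$ without fixed points. So the Euler characteristic of $H^*_c(\fA_v,\IC)$, which is concentrated in degree zero, equals that of the stalk at $o_v$. \qed

\section{The Satake category}

\subsection{Schubert subvarieties}
Let $\nu=\lam-\beta\in\Pi(\lam)$. Then $\Phi_\beta(\Delta^\lam)\ne0$, so the fixed point $o_\beta\in\CW^\lam_\beta$ exists.

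\begin{Lem}\label{L:emb}
For $v\ge\beta$ there are closed embeddings $\iota:\CW^\nu_{v-\beta}\to\CW^\lam_v$, which multiply $g_i$ by $s^{\beta_i}$ for all $i$. Along each string they are obtained by base change from a $\CK$-equivariant closed embedding $\CG^\nu\to\CG^\lam$.
\end{Lem}

\begin{proof}
Use Lemma~\ref{L:fact} to restrict functions on $\CW^\lam_v$ to $\{o_\beta\}\times\CW^0_{v-\beta}$, over the locus where the $w_a$ of the second factor are nonzero. Only the subsets $S$ contained in the second factor survive. For $a\in\bV_i$ in this factor, take as new variable $y_aw_a^{k}$, where $k=\sum_jc_{ij}\beta_j-\beta_i$. Then the surviving $\sm^\pm_S$ become those of $\CW^\nu_{v-\beta}$, since $\lam_i+\sum_jm_{ij}\beta_j-2\beta_i=\nu_i$. Restriction of dressings is surjective. So the image of $\CA$ is $\CC[\CW^\nu_{v-\beta}]$. This defines $\iota$, and its effect on $g_i$ is read off from the definitions.

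Fix a string. We claim that the maps $(\kappa,x)\mapsto\kappa\sigma(\iota x)$ descend along the smooth cover of $\CG^\nu$ by the schemes $\CK\times\CW^\nu_{v-\beta}$. It suffices to check this at general points. So let $\kappa\sigma(x)=\sigma(x')$, where the $w_a$ of $x$ are distinct and nonzero, and so are those of $x'$.

The points $\kappa\sigma(\iota x)$ and $\sigma(\iota x')$ lie over the same lattice. Hence $\kappa\sigma(\iota x)=\sigma(x'')$ for a unique $x''$ with $g_i(x'')=g_i(\iota x')$. Factorize $x''$ into a part at $s=0$ and a part away from $0$. The second part agrees with that of $\iota x'$, because $\kappa$ transports the elements $y_b\epsilon_2^{\otimes m_{ij}}$ at the nonzero roots in the same way for $\nu$ and for $\lam$. The first part is fixed by $\rho_i$, because this holds for $\iota x$ and rescalings commute with $\CK$. Its $B_i$ and $C_i$ vanish, since $g_i(x'')$ is divisible by $s^{\beta_i}$. So the first part is $o_\beta$, and $x''=\iota x'$.

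We obtain an equivariant map $\CG^\nu\to\CG^\lam$ over the closed embedding $L\mapsto s^{\beta_i}L$. The lattice of $g$ is divisible by $s^{\beta_i}$ exactly when $g$ is. So the base change of this map to $\CW^\lam_v$ is $\iota$, and it is empty if $v_i<\beta_i$. In particular the map is a closed embedding.
\end{proof}

Let $Z^\nu_v$ be the image of $\iota$; it is empty unless $v\ge\beta$. The embeddings commute with $T$, with the $h_i$ and with the moves. So direct image gives an exact functor $\Perv^\nu_\kk\to\Perv^\lam_\kk$, which preserves tameness and commutes with $\Phi$. This defines the objects $\Delta^\nu(E),\IC^\nu,\nabla^\nu(E)$ of $\Perv^\lam_\kk$, and completes the definition of $\Sat^\lam_\kk$.

An exact $\kk$-linear functor to perverse sheaves kills $\CF_v$ as soon as it kills all simple subquotients of $\CF_v$. (If $\kk$ is not a field, apply it to the finite length objects $\CF_v/\pi$, for all primes $\pi$ of $\kk$.) In particular, all objects of $\Sat^\lam_\kk$ are tame.

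\begin{Prop}\label{P:top}
Let $\CF\in\Sat^\lam_\kk$.
\begin{enumerate}
\item If $\CF_v\ne0$, then $\Phi(\CF)$ has a weight $\ge\lam-v$.
\item Let $\nu$ be a maximal weight of $\Phi(\CF)$, with weight space $E$. Then $\nu\in\Pi(\lam)$, and there are morphisms $\Delta^\nu(E)\to\CF\to\nabla^\nu(E)$ which induce the identity of $E$.
\end{enumerate}
\end{Prop}

\begin{proof}
The support of $\CF_v$ is a union of varieties $Z^\nu_v$. For $v\ge\beta=\lam-\nu$, it contains $Z^\nu_v$ if and only if the support of $\CF_\ell$ contains $\CG^\nu$. So this condition does not depend on $v\ge\beta$. If $\nu$ is maximal among the weights satisfying it, then $\CF_\beta$ is a nonzero skyscraper at $o_\beta$. This proves (1). It also shows that these $\nu$ are exactly the maximal weights of $\Phi(\CF)$.

Fix such a $\nu$. Any other $Z^{\nu'}_v$ in the support has $\beta'_j>\beta_j$ for some $j$. On its intersection with $Z^\nu_v$, the matrix $g_j$ of $\CW^\nu_{v-\beta}$ vanishes at $s=0$. By Proposition~\ref{P:chart}, this intersection has codimension at least two in $Z^\nu_v$.

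Remove these intersections and the singular locus from $Z^\nu_v$. What remains is open in the support of $\CF_v$. All simple subquotients of $\CF_v$ are lisse on it. By the remark above, applied to vanishing cycles of local submersions, $\CF_v$ is a shifted local system $\CE_v$ there. Likewise $\CF_\ell$ is a shifted local system $\CE_\ell$ on $\CG^\nu$ outside codimension two.

Using the moves and induction on $v$, we see that every $\CE_v$ is constant. Now take the chart of $\CG^\nu$ with $n=0$. The nonempty fibers of $\CK\times\CW^\nu\to\CG^\nu$ are cosets of the connected group of upper triangular matrices modulo $P$. So $\CE_\ell$ is constant too.

The fibers of $\CE_v$ and $\CE_{v-\alpha_i}$ are thus identified through $\CE_\ell$. Since $\CK$ has connected fibers, $\sL_i$ and $\sR_i$ both induce this identification. By the requirement on \eqref{E:square}, these identifications commute around every square in $\beta+\NN^I$. So all $\CE_v$ and $\CE_\ell$ are compatibly identified with the constant sheaf $E$.

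The sheaves $\Delta(E)$ and $\nabla(E)$ do not change if we delete a subset of codimension two from the smooth locus before extending. Adjunction therefore gives the morphisms in (2).
\end{proof}

\subsection{Proof of Theorem~\ref{T:weyl}(3)}
The functor $\Phi$ is exact, so it is faithful by Proposition~\ref{P:top}(1).

Let $M\subset\Phi(\CF)$ be a subpremodule. Perverse sheaves are noetherian objects, so there is a largest $\CF'\subset\CF$ with $\Phi(\CF')\subset M$. Dividing by it, we may assume that $\CF'=0$, and we must show that $M=0$. If not, $M$ contains a nonzero singular vector $\xi$, of some weight $\nu$.

Suppose that $\Phi(\CF)$ has a maximal weight $\nu'>\nu$. By Proposition~\ref{P:cyclic}(3), the morphism $\CF\to\nabla^{\nu'}(E')$ of Proposition~\ref{P:top} kills $\xi$. Pass to its kernel. After finitely many such steps we obtain $\CF_1\subset\CF$ such that $\xi\in\Phi(\CF_1)$ and $\nu$ is a maximal weight of $\Phi(\CF_1)$.

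Proposition~\ref{P:top} now gives a morphism $\Delta^\nu\to\CF_1$ sending the top vector to $\xi$. By Proposition~\ref{P:cyclic}(2), $\Phi$ of its image is generated by $\xi$, so it lies in $M$. This contradicts $\CF'=0$. Hence $\Phi$ is bijective on subobjects. Applying this to graphs of homomorphisms shows that $\Phi$ is full. \qed

\subsection{Factorizable objects}
Let $\kk$ be a field. Apply Lemma~\ref{L:fact} with $p_i^{(2)}=1$, over the locus where all $A_i^{(2)}(0)\ne0$. We call $\CF\in\Perv^\lam_\kk$ \emph{factorizable} if, for every decomposition $v=v^{(1)}+v^{(2)}$, the pull-back of $\CF_v$ is isomorphic there to $\CF_{v^{(1)}}\boxtimes\IC(\CW^0_{v^{(2)}})$.

\begin{Lem}\label{L:factors}
Every tame factorizable object lies in $\Sat^\lam_\kk$.
\end{Lem}

\begin{proof}
We use induction on $v$. Let $\CL$ be a composition factor of $\CF_v$, with support $\Sigma$. Let $\beta_i$ be the order of $A_i$ at $s=0$ at a general point of $\Sigma$, and put $\nu=\lam-\beta$.

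Suppose first that $\beta\ne v$, and factorize with $v^{(1)}=\beta$. The preimage of $\Sigma$ lies over $A_i^{(1)}=s^{\beta_i}$, and it maps isomorphically onto a dense open subset of $\Sigma$. By induction, the pull-back of $\CL$ has the form $\IC^{\nu'}_\beta\boxtimes\IC$. Its support forces $\nu'=\nu$. By the construction of $\iota$, $\CL$ agrees with $\IC^\nu_v$ on a dense open subset of $\Sigma$. So $\CL=\IC^\nu_v$.

Now let $\beta=v$. Then $h_\rho$ vanishes on $\Sigma$, so $\phi_{h_\rho}\CL=\CL$. By tameness, $\Sigma=\{o_v\}$. It remains to see that $\nu\in\Pi(\lam)$.

For each string through $v$, $\CL$ occurs in the pull-back of a simple equivariant sheaf on $\CG_\ell$. So $o_v$ is an isolated point of $\sigma^{-1}(\CK\sigma(o_v))$. If $2n>N$, then the matrices $\mat{s^n}{qs^{n-1}}0{s^{N-n}}$, $q\in\CC$, are obtained from $g(o_v)$ by row operations. They give a curve through $o_v$ in this set, which is impossible. Hence $\nu$ is dominant.

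Suppose that all $\lam_i$ vanish on some connected component of the support of $v$. The product of the corresponding $y_a$ is then a unit of positive weight. This contradicts the existence of $o_v$. So there is no such component, and $\nu\in\Pi(\lam)$ by \cite[Proposition 11.2]{Kac}.
\end{proof}

\subsection{Proof of Theorem~\ref{T:conv}}
The IC sheaf of the family $\CW^z_v$ factorizes. Restricting to $z=0$ shows that the object $\mathcal C$ of Proposition~\ref{P:fusion} is factorizable. So $\mathcal C\in\Sat^\lam_\kk$. By that proposition and Theorem~\ref{T:weyl}(2), $\Phi(\mathcal C)$ is the required tensor product.

For a given $v$, this module has a finite filtration in which each quotient is either some $L_\kk(\nu)$ or has no weights $\ge\lam-v$. By Theorem~\ref{T:weyl}(3), it comes from a filtration of $\mathcal C$. Quotients of the first kind correspond to $\IC^\nu$. Those of the second kind vanish on $\CW^\lam_v$, by Proposition~\ref{P:top}(1). \qed

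\subsection{Essential surjectivity}
We call a field \emph{clean} if $\Delta=\IC$ on all the unframed slices $\CW^0_v$, with coefficients in that field. In finite type these slices are smooth, so every field is clean.

\begin{Thm}\label{T:crit}
Let $G$ be any symmetric Kac--Moody group. Suppose that $\kk$ is a clean field, or a field of characteristic zero, or a principal ideal domain of characteristic zero with clean residue fields. Then $\Phi:\Sat^\lam_\kk\to\Rep^\lam_\kk$ is an equivalence.
\end{Thm}

\begin{proof}
A field of characteristic $p$ is the quotient by $p$ of a discrete valuation ring of characteristic zero. On both sides, the category over the field consists of the objects over that ring which are killed by $p$. So we may assume that $\kk$ has characteristic zero.

Over a clean field, $\Delta^\nu$ is factorizable in $\Perv^\nu$, so it lies in the Satake category. Each simple subquotient of $\Delta^\nu_{\kk,v}$ is a composition factor of its reduction to a residue field. So $\Delta^\nu_\kk\in\Sat^\lam_\kk$ when the residue fields are clean. Over a field of characteristic zero we use $\IC^\nu$ instead. In all cases $V_\kk(\nu)$ lies in the image of $\Phi$, for every $\nu\in\Pi(\lam)$.

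Let $\mathcal M$ be either $\Rep^\lam_\kk$ or the essential image of $\Sat^\lam_\kk$. It is a full subcategory of premodules with the following properties.
\begin{itemize}
\item[(i)] It is closed under finite sums and subquotients, and it contains $V_\kk(\nu)$ for $\nu\in\Pi(\lam)$.
\item[(ii)] If $\nu$ is a maximal weight of $M\in\mathcal M$, then $\nu\in\Pi(\lam)$. Moreover, there are maps $V_\kk(\nu)\otimes M_\nu\to M\to V_\kk^\vee(\nu)\otimes M_\nu$ which are the identity in weight $\nu$.
\item[(iii)] A premodule which is an increasing union of objects of $\mathcal M$ lies in $\mathcal M$.
\end{itemize}

For $\Rep^\lam_\kk$, the weights of $V(\nu)$ are weights of $V(\lam)$ by \cite[Proposition 11.2]{Kac}. Property (ii) follows from the Weyl symmetry of the weights and the presentation
$$
V_\ZZ(\nu)=U^-_\ZZ\Big/\sum_{i,\,k>\nu_i}U^-_\ZZ f_i^{(k)},
$$
for which see \cite[\S14.4, \S33.1]{Lu}. For the image of $\Phi$, we have already proved (i) and (ii). For (iii), an increasing chain of premodules comes from a chain in $\Sat^\lam_\kk$. By Proposition~\ref{P:top}(1), this chain stabilizes on each $\CW^\lam_v$, and hence on each $\CG_\ell$.

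We show that (i)--(iii) determine $\mathcal M$. Put $d_{\nu\mu}=\dim V(\nu)_\mu$. Suppose that $M\in\mathcal M$ is generated by one vector of weight $\mu$. We claim that $M_{\mu'}$ is generated over $\kk$ by at most $\sum_\nu d_{\nu\mu}d_{\nu\mu'}$ elements, the sum being over the weights $\nu\in\Pi(\lam)$ of $M$.

Indeed, let $\nu\ge\mu'$ be a maximal weight of $M$. The second map in (ii) sends the generator to $V_\kk^\vee(\nu)_\mu\otimes M_\nu$. Its $d_{\nu\mu}$ coordinates must generate $M_\nu$. So the image of the first map in (ii) is generated in weight $\mu'$ by $d_{\nu\mu}d_{\nu\mu'}$ elements. Divide by this image, and conclude by induction on the number of weights $\ge\mu'$.

Let $\mathcal P_\mu$ be the submodule of the finite sum $\bigoplus_{\nu\in\Pi(\lam)}V_\kk(\nu)\otimes V_\kk(\nu)_\mu^*$ generated by the sum $\mathbf 1$ of the identity tensors. It lies in $\mathcal M$. The modules $V(\nu)$ are absolutely simple and pairwise non-isomorphic. So $\mathcal P_\mu$ spans the whole sum over the fraction field, and its rank in weight $\mu'$ is $\sum_{\nu\in\Pi(\lam)}d_{\nu\mu}d_{\nu\mu'}$.

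Now take any $M\in\mathcal M$ and $\xi\in M_\mu$. Let $M'\subset\mathcal P_\mu\oplus M$ be generated by $(\mathbf 1,\xi)$. It surjects onto $\mathcal P_\mu$. By the claim, in each weight it needs no more generators than the rank of $\mathcal P_\mu$. So the surjection is an isomorphism, and there is a map $\mathcal P_\mu\to M$ sending $\mathbf 1$ to $\xi$.

The finitely generated objects of $\mathcal M$ are therefore exactly the quotients of finite sums of the $\mathcal P_\mu$. By (iii), this determines $\mathcal M$.
\end{proof}

\section{The case of affine $G$}

Let $G$ be untwisted affine of type ADE. Let $\delta=\sum\delta_i\alpha_i$ be the primitive imaginary root, so that $\delta_0=1$. We use one result from representation theory: over a field $\kk$, the module $V_\kk(\omega_0)$ is simple if and only if $\mathsf c\ne0$ in $\kk$. This is due to De Concini, Kac and Kazhdan \cite{DKK}; see also \cite{BK}.

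\subsection{Slices of level one}
Consider $\CW=\CW^{\omega_0}_{d\delta}$ with $d\ge1$. A set $S$ of type $\delta$ has a unique element $a$ in $\bV_0$. Put
$$
X=M^+_\delta(1),\qquad Y=M^-_\delta(1),\qquad Y_1=M^-_\delta(w_a).
$$

\begin{Lem}\label{L:plane}
\begin{enumerate}
\item We have $\{X,Y\}=-d$. The Hamiltonian flows of $X$ and $Y$ define a free action of $\GG_a^2$ on $\CW$.
\item Let $\Sigma\subset\CW$ be a nonempty closed Poisson subvariety at each point of which all the $w_a$ are equal. Then $\Sigma$ is the $\GG_a^2$-orbit of $o_{d\delta}$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $(\cdot,\cdot)$ be the form given by the Cartan matrix. For any $\lam$ and $v=d\delta$, we can grade $\CA$ so that $\deg w_a=2$ and
$$
\deg M_u^\pm(1)=\sum_i\lam_iu_i+(u,u).
$$
The bracket has degree $-2$. For $\lam=\omega_0$ the grading is positive, and the only generators of degree one are $X$ and $Y$.

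For $\lam=0$ and $d=1$ the grading is non-negative. So $\CW^0_\delta$ has a point at which all elements of positive degree vanish. Apply translations in $w$ and the torus $T$. We obtain points of $\CW^0_\delta$ at which all $w_a$ equal any given $\zeta$, the product $\prod y_a$ equals any given $\eta\ne0$, and $M^\pm_u(\psi)=0$ for $u\ne0,\delta$.

By factorization, $d$ such points with distinct nonzero $\zeta_1,\dots,\zeta_d$ give a point $x\in\CW$ and a partition $\bV=\bigsqcup S_t$. In $X$, $Y$ and $Y_1$, the terms with $S\ne S_1,\dots,S_d$ add up to functions vanishing to second order at $x$. They do not contribute to brackets at $x$.

Brackets of the remaining terms involve only derivatives in the directions that move each cluster $S_t$ as a whole. So we may compute them after setting $w_a=\zeta_t$ on $S_t$. Since $(\delta,\delta)=0$, we then have $\sm^+_{S_t}=\eta_t$ and $\sm^-_{S_t}=\zeta_t/\eta_t$. Hence at $x$ we have
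\begin{equation}\label{E:values}
\begin{gathered}
XY=\sum_t\eta_t\cdot\sum_t\zeta_t/\eta_t,\qquad h_i=\delta_i\sum_t\zeta_t,\\
\{X,Y\}=-d,\qquad\{X,Y_1\}=-2h_0 .
\end{gathered}
\end{equation}

The bracket $\{X,Y\}$ has degree zero, so it is the constant $-d$. The derivations $\{X,\cdot\}$ and $\{Y,\cdot\}$ therefore commute. They have degree $-1$, so they are locally nilpotent. They translate the values of $(X,Y)$. This proves (1).

For (2), we first show that $dh_0=XY$ on $\Sigma$. For $d=1$ this is an identity on $\CW$, so let $d\ge2$. The element $\{X,Y_1\}+2h_0$ is $T$-invariant of degree two. So it is a linear combination of the $h_i$ and $XY$. By \eqref{E:values}, it is a combination of the $h_i-\delta_ih_0$, and these vanish on $\Sigma$.

The ideal of $\Sigma$ is Poisson, and it contains $d\sum_{a\in\bV_0}w_a^2-h_0^2$. Bracketing with $Y$ shows that it contains $dY_1-h_0Y$. Bracketing this with $X$ shows that it contains $XY-dh_0$.

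So $h_i-\delta_iXY/d$ lies in this ideal for every $i$. At a point of $\Sigma$ with $X=Y=0$, all the vector fields $\{h_i,\cdot\}$ therefore vanish. Such a point is $o_{d\delta}$. Since $\Sigma$ is stable under $\GG_a^2$, it is the orbit of this point.
\end{proof}

\begin{Prop}\label{P:clean}
A field $\kk$ in which $\mathsf c\ne0$ is clean.
\end{Prop}

\begin{proof}
Let $\CF$ be the kernel of $\Delta^{\omega_0}\to\IC^{\omega_0}$. Since $V_\kk(\omega_0)$ is simple, Theorem~\ref{T:weyl} gives $\Phi(\CF)=0$. The variety $\CW^0_u$ is covered by translates of an open subset of $\CW^{\omega_0}_u$. So $\CF_u=0$ implies that $\Delta=\IC$ on $\CW^0_u$, and it suffices to prove that $\CF=0$.

Suppose not, and let $v$ be minimal with $\CF_v\ne0$. The charts with $2n\le N$ cover each $\CG_\ell$, so $\omega_0-v$ is dominant. In type ADE this means that $v=d\delta$ \cite[\S12.6]{Kac}, and clearly $d\ge1$.

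At a point where the $w_a$ are not all equal, $\CW^{\omega_0}_v$ factorizes into two smaller slices. On both we have $\Delta=\IC$, so $\CF_v$ vanishes at that point. The support $\Sigma$ of $\CF_v$ is preserved by all local analytic automorphisms, so it is a Poisson subvariety. By Lemma~\ref{L:plane}, $(X,Y)$ identifies $\Sigma$ with $\BA^2$.

The sheaf $\CF_v$ is $\GG_a^2$-equivariant, so it is a nonzero shifted constant sheaf on this plane. The set $\fA_v\cap\Sigma$ is the line $Y=0$. Hence $\Phi_v(\CF)\ne0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{T:equiv}}
Part (1) follows from Proposition~\ref{P:clean} and Theorem~\ref{T:crit}.

For (2), suppose that $\mathsf c=0$ in $\kk$ and that $V_\kk(\omega_0)=\Phi(\CF)$ with $\CF\in\Sat^{\omega_0}_\kk$. By Proposition~\ref{P:top}, $\CF$ is a quotient of $\Delta^{\omega_0}$. The module $V_\kk(\omega_0)$ has a nonzero proper submodule. By Theorem~\ref{T:weyl}(3), it comes from a subobject $\CF'\subset\CF$.

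A maximal weight of this submodule has the form $\omega_0-d\delta$ with $d\ge1$. Then $\CF'_{d\delta}$ is a nonzero skyscraper sheaf. On the other hand, every subquotient of $\Delta^{\omega_0}_{d\delta}$ is equivariant for the free action of $\GG_a^2$ of Lemma~\ref{L:plane}. This is a contradiction. \qed

\end{document}
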